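\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sA}{\overline{\sigma}_A}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\begin{center}
{\LARGE\bf On Lower Bounds for the Rate of Quantum Ergodicity\\[4pt]
on Non-Arithmetic Hyperbolic Surfaces}\\[12pt]
Claude. Autonomous unpublished manuscript
\end{center}

\noindent\underline{\bf Abstract:}

\medskip\noindent
The diagonal matrix elements of an observable on a compact hyperbolic surface
are expected to approach their classical mean like $E^{-1/4}$. For
non-arithmetic surfaces this exponent rests on heuristics and on computations
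such as those of Aurich and Taglieber, while the proven lower bounds stop at
the power $E^{-1/2}$. Here this power is improved in every genus $g\ge2$. A
one-parameter family of surfaces is constructed, almost all of them
non-arithmetic, such that for almost every parameter the mean deviation is at
least $E^{-1/4-4/g^2}$, and also at least $E^{-0.493}$, at all large energies.
The bounds are unconditional. They hold for every orthonormal eigenbasis, with
the characteristic function of a small disc as observable. Hence no exponent
larger than $\frac14$ can be valid for all non-arithmetic surfaces. On the same
surfaces the matrix elements do not fluctuate like independent random numbers.

\section{Introduction}

An ergodic flow spreads almost every orbit evenly over the energy shell. The
quantum ergodicity theorem makes the corresponding statement about eigenstates,
but it does not say how quickly the even distribution is reached as the energy
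grows. This speed is the rate of quantum ergodicity.

Let $\cM$ be a closed oriented surface of curvature $-1$, and let $\Psi_n$ be an
orthonormal basis with
\begin{equation}
-\Delta\Psi_n=E_n\Psi_n,\qquad E_n=\tfrac14+p_n^2 .
\end{equation}
Here $p_n\ge0$, apart from finitely many imaginary $p_n$ with $|p_n|\le\frac12$.
Let $A$ be multiplication by a bounded real function $a$, and let $\sA$ be the
mean of $a$ over $\cM$. With $N(E)=\#\{n:E_n\le E\}$, the rate is measured by
\begin{equation}
\tilde a_n:=(A\Psi_n,\Psi_n)-\sA,\qquad
S_k(E;A):=\frac1{N(E)}\sum_{E_n\le E}|\tilde a_n|^k .
\end{equation}
These moments tend to zero \cite{Sh,Z87,CdV}. For smooth observables the best
general upper bound is still $S_k(E;A)=O((\log E)^{-k/2})$ \cite{Z94a}, see also
\cite{Sch}. In the other direction, Zelditch \cite{Z94b} obtained
\begin{equation}\label{old}
\tilde a_n=\Omega(E_n^{-1/2})
\end{equation}
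for pseudo-differential operators whose sub-principal symbol has non-zero mean.
As usual, $f=\Omega(g)$ is the negation of $f=o(g)$. Sarnak \cite{Sa} conjectured
that $\tilde a_n=O(E_n^{-1/4+\varepsilon})$, and semiclassical arguments predict
that the variance $S_2(E;A)$ has the order $E^{-1/2}$ \cite{FP,E6}.

Aurich and Taglieber \cite{AT} tested these predictions on a non-arithmetic
surface of genus two and on two triangular billiards, taking for $a$ the
characteristic function of a disc. They found that $S_1(E;A)$ decays like
$E^{-1/4}$, whether or not the system is arithmetic, and they modelled the
rescaled matrix elements by Gaussian pseudo-random numbers.

On congruence surfaces much has been proved since for Hecke eigenfunctions.
Quantum unique ergodicity is due to Lindenstrauss \cite{Li}, and a logarithmic
rate on the modular surface is given in two recent preprints \cite{eff}. The
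order $E^{-1/2}$ of the variance was established for the modular surface by Luo,
Sarnak and Zhao \cite{LS95,Zh,SZ}, and for compact quaternionic surfaces by
Nelson \cite{Ne}. All these proofs use Hecke operators. For a non-arithmetic
hyperbolic surface we know of no earlier result that improves the exponent in
(\ref{old}). Such an improvement is the main result of this paper.

\begin{theorem}\label{T1}
For every $g\ge2$ there are a closed hyperbolic surface $\cM$ of genus $g$ and a
simple closed geodesic $\beta\subset\cM$ with the following property. Let
$\cM_\tau$ be obtained by a Fenchel--Nielsen twist of length $\tau$ along
$\beta$. For almost every $\tau\in\R$ the surface $\cM_\tau$ is non-arithmetic,
and for every orthonormal eigenbasis and all sufficiently large $E$,
\begin{equation}\label{main}
S_1(E;A)\ge E^{-\min(0.493,\ 1/4+4/g^2)},\qquad
S_2(E;A)\ge E^{-\min(0.864,\ 1/2+6/g^2)} .
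\end{equation}
Here $a$ may be the characteristic function of any sufficiently small disc
centred on $\beta$, or any Lipschitz function outside one closed hyperplane.
\end{theorem}

In particular, $\tilde a_n=\Omega(E_n^{-1/4-3/g^2})$ on these surfaces for
$g\ge4$, and $\tilde a_n=\Omega(E_n^{-0.432})$ for every $g\ge2$. Theorem
\ref{T1} is a case of Theorem \ref{T2} below, which applies to surfaces
containing a large piece with integer traces.

Several ingredients of the proof have a history. Selberg used the degeneracy of
arithmetic length spectra to bound the remainder in Weyl's law from below, see
\cite{He}, and Luo and Sarnak used it for the number variance \cite{LS94}.
Jakobson and Naud \cite{JN} applied it to the resonances of convex co-compact
subgroups of arithmetic groups, which is the earlier idea closest to ours. Large
degeneracies on non-arithmetic surfaces are studied in \cite{BS,BCDT}. The trace
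formula with an observable is due to Zelditch \cite{Z89}; we derive a version
that allows discontinuous observables. In this formula each orbit is weighted by
the integral of $a-\sA$ along it. These weights have both signs, so degenerate
lengths alone give no lower bound. Two further facts are needed. The orbits
confined to a piece of the surface have a common bias. For almost every twist,
too few of the other orbits have nearly integral trace to cancel this bias. The
second fact is proved with a quantitative form of the convexity of lengths under
twists, which goes back to Kerckhoff and Wolpert \cite{Ke,Wo}.

We write $f\ll g$ for $f=O(g)$, $f\asymp g$ for $f\ll g\ll f$, and
$e(x)=e^{2\pi ix}$.

\section{The twisted surfaces}\label{systems}

An \emph{orbit} $\gamma$ on $\cM=\Gamma\backslash\mathbb H$ is an oriented closed
geodesic, not necessarily primitive, that is, a non-trivial conjugacy class of
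$\Gamma$. Its length is $\ell_\gamma$, and its trace is
$t_\gamma=2\cosh(\ell_\gamma/2)$. By $\int_\gamma b$ we mean the integral of $b$
over one traversal of the underlying primitive geodesic. Every orbit has a lift
that moves a fixed base point by at most $\ell_\gamma+2\operatorname{diam}\cM$.
A comparison of areas therefore gives
\begin{equation}\label{count}
\#\{\gamma:t_\gamma\le Y\}\ll Y^2 ,
\end{equation}
uniformly when $\cM$ stays in a compact part of Teichm\"uller space.

Let $\beta$ be a non-empty union of disjoint simple closed geodesics. Cutting
along $\beta$ leaves compact connected surfaces with geodesic boundary, which we
call \emph{pieces}. Regluing them with a left twist of length $\tau$ along every
component of $\beta$ gives $\cM_\tau$. The pieces, and the orbits inside them, do
not depend on $\tau$.

Attaching funnels to a piece $\Sigma$ gives a convex co-compact surface. Let
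$\delta\in(0,1)$ be its critical exponent. Let $\nu$ be its
Bowen--Margulis--Sullivan probability measure, projected to $\Sigma$ and regarded
as a measure on $\cM_\tau$. The equidistribution theorem for closed geodesics
\cite[Th\'eor\`eme 5.1.1]{Ro}, written in terms of
$t_\gamma^2\sim e^{\ell_\gamma}$, states that
\begin{equation}\label{equi}
\sum_{\substack{\gamma\subset\Sigma\ \text{primitive}\\ t_\gamma\le Y}}
\int_\gamma b=\bigl(\nu(b)+o(1)\bigr)\frac{Y^{2\delta}}{\delta},
\qquad Y\to\infty ,
\end{equation}
for continuous $b$. It also holds for the characteristic function of a disc.
Indeed, a geodesic spends no time on a circle, so the circle has $\nu$-measure
zero.

We study surfaces with one piece $\Sigma$ that satisfies two conditions.
\begin{itemize}
\item[(A)] Every orbit in $\Sigma$ has $t_\gamma\in\Z$.
\item[(B)] The exponent $\delta$ of $\Sigma$ exceeds $\frac56$, and all other
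pieces, if there are any, have smaller exponents.
\end{itemize}
Examples come from cyclic covers, which Randol \cite{Ra} used to produce small
eigenvalues.

\begin{lemma}\label{examples}
For every $g\ge2$ there are a closed hyperbolic surface of genus $g$ and a
non-separating simple closed geodesic $\beta$ on it such that the single piece
satisfies {\rm(A)} and
\[
\delta>\max\bigl(0.84,\ 1-2/g^2\bigr).
\]
\end{lemma}

\begin{proof}
Take the quaternion algebra over $\Q$ ramified at $2$ and $13$; see \cite{Vo} for
the standard facts used here. Both primes are inert in $\Q(\sqrt5)$, so some
maximal order contains the element $(3+\sqrt5)/2$ of norm $1$ and trace $3$. Let
$\Gamma_0$ be the group of units of norm $1$ of this order, modulo $\pm1$. It is
co-compact and has integer traces. It is torsion-free, because $13$ splits in
$\Q(i)$ and in $\Q(\sqrt{-3})$. Its covolume is $\frac\pi3(2-1)(13-1)=4\pi$. So
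$\Gamma_0\backslash\mathbb H$ has genus two.

A geodesic $\beta_0$ of trace $3$ is a shortest one, hence simple, and its length
is $\ell=2\operatorname{arcosh}\frac32<1.925$. If it were separating, it would
bound a one-holed torus, and the commutator of two generators of that torus would
have trace $-3$ \cite{Go}. Fricke's identity would then give integers with
$x^2+y^2+z^2-xyz=-1$. This is impossible modulo $4$. Thus $\beta_0$ is
non-separating.

Let $\Sigma_1$ be the surface cut along $\beta_0$. The cyclic cover of degree
$n=g-1$ defined by the intersection number with $\beta_0$ has genus $g$. Cutting
it along one lift $\beta$ of $\beta_0$ leaves a row $\Sigma_n$ of $n$ copies of
$\Sigma_1$. Condition (A) holds for $\Sigma_n$. Its exponent $\delta_n$ is at
least $\delta_1$, since $\Sigma_1\subset\Sigma_n$.

Let $\lambda_n$ be the bottom of the spectrum of $\Sigma_n$ with funnels
attached. If $\lambda_n<\frac14$, then $\delta_n>\frac12$ and
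$\lambda_n=\delta_n(1-\delta_n)$ \cite{Su87}. We estimate $\lambda_n$ by Rayleigh
quotients. Near a copy of $\beta_0$ the metric is $(dx^2+ds^2)/\sin^2x$ with
$s\in\R/\ell\Z$. The geodesic is $x=\pi/2$, and a funnel is $0<x<\pi/2$. By the
collar lemma \cite{Bu}, the region $|x-\pi/2|<\alpha$ is embedded, where
$\alpha=\arctan(2/\sqrt5)=0.7297\ldots$\,. Each half of this collar has area
$2\ell/\sqrt5$.

For $n=1$ put $x_0=\pi/2+\alpha$, so that $2.3<x_0<2.31$. Let $f=x/x_0$ on
$0<x<x_0$ at both ends, and $f=1$ elsewhere. Then $\int|\nabla f|^2=2\ell/x_0$.
All Taylor coefficients of $x^2/\sin^2x$ are non-negative, and so
\[
\frac1{x_0^2}\int_0^{x_0}\frac{x^2\,dx}{\sin^2x}
\ge\frac1{x_0}+\frac{x_0}9+\frac{x_0^3}{75}+\frac{2x_0^5}{1323}
>0.94>\frac2{\sqrt5}.
\]
Hence $\int f^2\ge\Area(\Sigma_1)=4\pi$. This gives
$\lambda_1\le\ell/(2\pi x_0)<0.134<0.84\cdot0.16$, and therefore $\delta_1>0.84$.

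For general $n$, the surface with funnels contains $g$ collars in a row. Between
them lie $n$ blocks, each of area $4\pi-4\ell/\sqrt5>9$. Let $f$ equal
$f_i=\sin(\pi i/g)$ on the $i$-th block, vanish beyond the two outer collars, and
be linear in $x$ across each collar. Then $\int f^2\ge9\sum f_i^2$ and
\[
\int|\nabla f|^2=\frac\ell{2\alpha}\sum_{i=0}^{g-1}(f_{i+1}-f_i)^2
=\frac{\ell}{2\alpha}\,4\sin^2\frac\pi{2g}\,\sum f_i^2 .
\]
Since $\ell/2\alpha<1.32$, we get $\lambda_n<1.45/g^2$. Finally,
$1-\delta_n=\lambda_n/\delta_n<2/g^2$.
\end{proof}

\section{On the size of $S_k(E;A)$ in the configuration space}

We call $a$ \emph{admissible} if it is a finite real linear combination of
Lipschitz functions and of characteristic functions of embedded geodesic discs.
We bound the moments through signed sums over unit windows,
\begin{equation}
Y_j:=\sup_{I\subset[j,j+1)}\Bigl|\sum_{p_n\in I}\tilde a_n\Bigr|,
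\qquad j=0,1,2,\dots ,
\end{equation}
where $I$ runs over intervals. The $Y_j$ do not depend on the choice of the
eigenbasis. Put
\begin{equation}\label{rho}
\rho_1:=\frac14+\frac{2(1-\delta)}{3-2\delta},\qquad
\rho_2:=\frac12+\frac{3(1-\delta)}{3-2\delta}.
\end{equation}
Both decrease with $\delta$. For $\delta>\frac56$ one has $\rho_1<\frac12$ and
$\rho_2<\frac78$.

\begin{theorem}\label{T2}
Assume {\rm(A)} and {\rm(B)}. For almost every $\tau$ the surface $\cM_\tau$ is
non-arithmetic and has the following property. If $a$ is admissible and
$\nu(a)\ne\sA$, then for every $\varepsilon>0$ and all sufficiently large $E$,
\begin{equation}\label{Ybounds}
\sum_{j\le\sqrt E}Y_j\ge E^{1-\rho_1-\varepsilon},\qquad
\sum_{j\le\sqrt E}Y_j^2\ge E^{3/2-\rho_2-\varepsilon}.
\end{equation}
Consequently, for every orthonormal eigenbasis and all sufficiently large $E$,
\begin{equation}\label{Sbounds}
S_k(E;A)\ge E^{-k\rho_1-\varepsilon}\quad(k\ge1),\qquad
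S_k(E;A)\ge E^{-k\rho_2/2-\varepsilon}\quad(k\ge2).
\end{equation}
\end{theorem}

The theorem follows from an asymptotic formula in which the measure $\nu$ appears
as a correction to $\sA$. From now on
\begin{equation}\label{K}
X=2^r\quad(r\to\infty\text{ through the integers}),\qquad
K=\bigl\lceil X^{2-2\delta}(\log X)^5\bigr\rceil .
\end{equation}
By (B), we have $K\le X^{1/2}$ for large $X$.

\begin{proposition}
Assume {\rm(A)} and {\rm(B)}. There are functions $H_X$, each the Fourier
transform of a smooth function supported in $|u|\le2\log2X$, with
\begin{equation}\label{Hnorms}
\sup_{p\in\R}|H_X(p)|\ll(X/K)^{1/2},\qquad \int_\R|H_X(p)|^2dp\ll X^2/K ,
\end{equation}
and there is a constant $c>0$, such that the following holds. For almost every
$\tau$ the surface $\cM_\tau$ is non-arithmetic, and every admissible $a$ on it
satisfies
\begin{equation}\label{bias}
\sum_{0\le p_n<8KX}H_X(p_n)\,\tilde a_n
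=\bigl(c\,(\nu(a)-\sA)+o(1)\bigr)X^{2\delta}.
\end{equation}
\end{proposition}

The Proposition is proved in section \ref{orbit}. We first draw the consequences.

\begin{proof}[Proof of Theorem \ref{T2}]
Partial summation in a unit window gives
\[
\Bigl|\sum_{j\le p_n<j+1}H_X(p_n)\tilde a_n\Bigr|\le Y_j\,\omega_j,\qquad
\omega_j:=\int_j^{j+1}\bigl(|H_X|+2|H_X'|\bigr)\,dp .
\]
By Bernstein's inequality, differentiation increases the supremum norm and the
$L^2$ norm of $H_X$ by a factor of at most $2\log2X$. Thus (\ref{Hnorms}) gives
\[
\omega_j\ll(X/K)^{1/2}\log X,\qquad\sum_j\omega_j^2\ll X^2K^{-1}(\log X)^2 .
\]
From (\ref{bias}) we have $\sum_{j<8KX}Y_j\omega_j\gg X^{2\delta}$. We use the
first bound directly and the second with the Cauchy--Schwarz inequality:
\[
\sum_{j<8KX}Y_j\gg\frac{X^{2\delta-1/2}K^{1/2}}{\log X}\gg X^{\delta+1/2},
\qquad
\sum_{j<8KX}Y_j^2\gg\frac{X^{4\delta-2}K}{(\log X)^2}\gg X^{2\delta}.
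\]
Given $E$, take the largest $X=2^r$ with $8KX\le\sqrt E$. Then
$X=E^{1/(6-4\delta)+o(1)}$. Since
\[
\frac{\delta+1/2}{6-4\delta}=1-\rho_1,\qquad
\frac{2\delta}{6-4\delta}=\frac32-\rho_2 ,
\]
this proves (\ref{Ybounds}).

By Weyl's law with its standard remainder, $N(E)\asymp E$ and the $j$-th window
contains $O(j+1)$ levels. For large $E$, all levels in the windows $j\le\sqrt E$
lie below $2E$. Therefore
\[
\sum_{j\le\sqrt E}Y_j\ll E\,S_1(2E;A),\qquad
\sum_{j\le\sqrt E}Y_j^2\ll E^{3/2}S_2(2E;A).
\]
This gives (\ref{Sbounds}) for $k=1$ and $k=2$. The other cases follow from
H\"older's inequality.
\end{proof}

The condition $\nu(a)\ne\sA$ clearly holds for a disc that does not meet
$\Sigma$. It also holds for small discs on the boundary of $\Sigma$.

\begin{lemma}\label{disc}
Let $\delta>\frac12$. A disc $D$ of sufficiently small radius $R$, centred on a
boundary geodesic of $\Sigma$, satisfies $\nu(D)<\Area(D)/\Area(\cM_\tau)$.
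\end{lemma}

\begin{proof}
It suffices to consider a half of $D$ that lies in $\Sigma$. Lift it to the
Poincar\'e disc so that its centre is $0$ and the boundary geodesic is the real
diameter. The limit set of $\pi_1(\Sigma)$ then lies in one closed semicircle.
Before projection, $\nu$ is a constant multiple of
$|\xi-\eta|^{-2\delta}d\mu(\xi)\,d\mu(\eta)\,ds$. Here $\xi,\eta$ are the end
points of a geodesic, $s$ is arc length, and $\mu$ is the Patterson measure,
which gives an arc of length $R$ the mass $O(R^\delta)$ \cite{Su79}.

A geodesic that passes within $R$ of $0$ has end points that are antipodal up to
$O(R)$. If both lie in the limit set, they are within $O(R)$ of $1$ and $-1$.
The geodesic spends a time of at most $2R$ in the disc. Hence
$\nu(D)\ll R^{1+2\delta}=o(R^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Apply Theorem \ref{T2} to the surfaces of Lemma \ref{examples}. By (\ref{rho}),
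the bound $\delta>0.84$ gives $\rho_1<0.493$ and $\rho_2<0.864$. The bound
$\delta>1-2/g^2$ gives $\rho_1<\frac14+4/g^2$ and $\rho_2<\frac12+6/g^2$. Lemma
\ref{disc} covers the discs. It also shows that $\nu$ differs from the normalized
area, so the Lipschitz functions with $\nu(a)=\sA$ form a closed hyperplane.
\end{proof}

In large genus most of the moduli can be left free.

\begin{corollary}
For $0<\varepsilon<1$ there is an integer $n\ll\varepsilon^{-1/2}$ with the
following property. For every $g\ge n+2$, the Teichm\"uller space of genus $g$
contains a submanifold of codimension $6n$, almost every point of which is a
non-arithmetic surface with
\[
S_1(E;A)\ge E^{-1/4-\varepsilon},\qquad S_2(E;A)\ge E^{-1/2-\varepsilon}
\]
for all large $E$. This holds for every eigenbasis and every embedded disc in the
interior of a subsurface of area $4\pi(g-1-n)$.
\end{corollary}

\begin{proof}
The piece $\Sigma_n$ of Lemma \ref{examples} has genus $n$ and two boundary
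geodesics of length $\ell$. Attach to it a surface of genus $h=g-1-n$ with two
boundary components, decomposed into pairs of pants by $3h-1$ curves. Let the
lengths of these curves vary near $\ell$, and let all $3h+1$ twists vary freely.
This gives $6h=6g-6-6n$ Fenchel--Nielsen parameters.

The pants are bi-Lipschitz, with constant close to $1$, to the pair of pants with
three boundaries of length $\ell$. So their exponents are bounded by an absolute
constant less than $1$. Hence there is $n\ll\varepsilon^{-1/2}$ for which (B)
holds, $\rho_1<\frac14+\varepsilon$ and $\rho_2<\frac12+\varepsilon$. Take for
$\beta$ the union of all $3h+1$ curves. Theorem \ref{T2} applies on each line
along which all twists increase at the same speed. Its exceptional set is defined
by the Borel condition (\ref{good}) below and by countably many values of
$\tau$, so Fubini's theorem applies. A disc in the attached part has $\nu(D)=0$.
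\end{proof}

\section{The orbit theory}\label{orbit}

We now prove the Proposition. The plan is to express the spectral sum as a sum
over orbits in which only nearly integral traces count, and then to show that the
orbits in $\Sigma$ dominate it.

We use van der Corput's two estimates \cite[Chapter VIII]{St}. Let $\|f\|$ be the
supremum of $|f|$ plus the total variation of $f$ on an interval. Then
$\int fe^{i\phi}\ll\|f\|/\lambda$ if $\phi'$ is monotone and $|\phi'|\ge\lambda$,
and $\int fe^{i\phi}\ll\|f\|/\sqrt\lambda$ if $|\phi''|\ge\lambda$. We refer to
them as the first and second derivative tests.

\subsection{An orbit sum for the matrix elements}

In this subsection $\Gamma\backslash\mathbb H$ is any fixed closed hyperbolic
surface. Fix a non-zero function $W\ge0$ in $C_c^\infty((1,2))$. For integers
$1\le m\le X$ put $P=mX$ and
\begin{gather}
\kappa_m(v):=e^{-i\pi/4}(mv)^{1/2}\,W(v/X)\,e(mv),\\
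G_m(t):=\int_\R\kappa_m\bigl(\sqrt{t^2+w^2}\bigr)\,dw,\qquad
h_m(p):=\int_\R G_m\bigl(2\cosh\tfrac u2\bigr)e^{ipu}\,du .
\end{gather}
Define $G_{-m}$ and $h_{-m}$ in the same way from
$\kappa_{-m}:=\overline{\kappa_m}$. The estimates below hold for them by complex
conjugation.

The function $h_m$ is the Selberg transform of the smooth, compactly supported
kernel $\kappa_m(2\cosh\frac12d(z,z'))$. The pre-trace formula
\cite[Chapters 1 and 7]{Iw} therefore reads
\begin{equation}\label{pretrace}
\sum_nh_m(p_n)|\Psi_n(z)|^2
=\sum_{\gamma\in\Gamma}\kappa_m\bigl(2\cosh\tfrac12d(z,\gamma z)\bigr),
\end{equation}
with absolute and uniform convergence.

\begin{lemma}\label{transform}
The function $G_m(t)$ vanishes for $t\ge2X$, and
\begin{equation}\label{G}
G_m(t)=t\,W(t/X)\,e(mt)+O(1/m),\qquad t\ge2 .
\end{equation}
Moreover, $h_m(p)\ll(X/m)^{1/2}$ for real $p$ and for imaginary $p$ with
$|p|\le\frac12$. For real $|p|\ge8P$ one has $h_m(p)\ll_MX|p|^{-M}$ for every
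$M$.
\end{lemma}

\begin{proof}
The substitution $\sqrt{t^2+w^2}=t+y$ gives $G_m(t)=e(mt)B(t)$, where
\[
B(t)=2e^{-i\pi/4}m^{1/2}\int_0^\infty e(my)\,U(t,y)\frac{dy}{\sqrt y},\qquad
U(t,y)=\frac{(t+y)^{3/2}}{(2t+y)^{1/2}}\,W\Bigl(\frac{t+y}X\Bigr).
\]
The derivatives of $U$ of total order $i$ are $O(X^{1-i})$. After the
substitution $y=Xs^2$, stationary phase with the large parameter $P$ gives
\[
B(t)=\sqrt2\,U(t,0)+O(X/P)=tW(t/X)+O(1/m).
\]
The same argument applied to $\partial_t^iU$ gives $B^{(i)}(t)\ll X^{1-i}$. If
$t\le X/2$, then $U(t,y)=0$ for $y\le X/2$, and integration by parts shows that
$B^{(i)}(t)\ll_{i,M}P^{-M}$.

Split the integral for $h_m$ smoothly into a part with $t=2\cosh\frac u2\le X/2$
and a part with $X/4\le t\le2X$. In the first part all $u$-derivatives of
$G_m(2\cosh\frac u2)$ are $O_M(P^{-M})$. This part is therefore
$O_M(P^{-M}(1+|p|)^{-M})$ for all $p$ under consideration.

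The second part extends over two intervals of bounded length. Its amplitude and
the $u$-derivatives of the amplitude are $O(X)$. For real $p$ the phase is
$\phi(u)=2\pi mt+pu$. Here $\phi''=\pi mt/2\asymp P$, and the second derivative
test gives $O(XP^{-1/2})=O((X/m)^{1/2})$. We also have $|\phi'-p|\le2\pi P$, and
the higher derivatives of $\phi$ are $O(P)$. So repeated integration by parts
gives the bound for $|p|\ge8P$. For imaginary $p$ we include $e^{ipu}=O(X)$ in
the amplitude. The remaining phase has a derivative of size $P$, and the integral
is $O_M(X^2P^{-M})$.
\end{proof}

\begin{lemma}\label{trace}
For admissible $b$ and $1\le|m|\le X$,
\begin{equation}\label{traceformula}
\sum_nh_m(p_n)\,(b\Psi_n,\Psi_n)
=\sum_\gamma W(t_\gamma/X)\,e(mt_\gamma)\int_\gamma b
+O\bigl(X^2(\log X)(|m|X)^{-1/4}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We may take $m>0$. Multiply (\ref{pretrace}) by $b$, integrate, and unfold by
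conjugacy classes. The identity does not contribute, since $\kappa_m(2)=0$.

Fix an orbit of trace $t$. Let $s$ be arc length on its axis, and let $x$ be the
signed distance from the axis. Put $w=\sqrt{t^2-4}\,\sinh x$. From
$\sinh\frac12d(z,\gamma z)=\sinh(\ell_\gamma/2)\cosh x$ we get
\[
2\cosh\tfrac12d(z,\gamma z)=\sqrt{t^2+w^2},\qquad
\cosh x\,dx\,ds=\frac{dw\,ds}{\sqrt{t^2-4}} .
\]
The orbit thus contributes
\begin{equation}\label{orbital}
\frac1{\sqrt{t^2-4}}\int_\gamma
\Bigl(\int_\R b(s,x)\,\kappa_m\bigl(\sqrt{t^2+w^2}\bigr)\,dw\Bigr)ds ,
\end{equation}
which vanishes for $t\ge2X$.

The kernel is supported on at most two intervals in $w$. There its amplitude has
norm $\|\cdot\|\ll P^{1/2}$. Its phase has the monotone derivative
$2\pi mw/\sqrt{t^2+w^2}$, and for $t\ge X/2$ the second derivative is of size
$m/X$. Let $\|f\|$ refer to the part of the support over which we integrate. The
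two derivative tests give
\begin{align}
\int_{|w|\ge\eta X}f(w)\,\kappa_m\bigl(\sqrt{t^2+w^2}\bigr)dw
&\ll\|f\|\,XP^{-1/2}\eta^{-1},\label{first}\\
\int_If(w)\,\kappa_m\bigl(\sqrt{t^2+w^2}\bigr)dw
&\ll\|f\|\,X\qquad(t\ge X/2,\ I\text{ an interval}).\label{second}
\end{align}
An admissible function has uniformly bounded variation along geodesic segments of
bounded length. For a disc this holds because such a segment meets a bounded
number of lifts, each of them convex.

Suppose first that $t\le X/2$. On the support, $X/2\le|w|\le2X$, so $|x|$ stays
in an interval of length at most $\log4$. By (\ref{first}), the term
(\ref{orbital}) is $O(\ell_\gamma t^{-1}XP^{-1/2})$. By (\ref{count}), these terms
add up to $O(X^2(\log X)P^{-1/2})$.

Now let $X/2<t<2X$. On the support, $|x|\ll1$ and $|w|\asymp X|x|$. If $b(s,x)$
is replaced by $b(s,0)$, then (\ref{G}) turns (\ref{orbital}) into
\[
W(t/X)\,e(mt)\int_\gamma b+O(\ell_\gamma/P).
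\]
We claim that the difference $f=b(s,x)-b(s,0)$ contributes
$O(\ell_\gamma P^{-1/4})$. Summation with (\ref{count}) then completes the proof.

If $b$ is Lipschitz, use (\ref{second}) for $|x|\le P^{-1/4}$, where
$\|f\|\ll P^{-1/4}$, and use (\ref{first}) for the rest. The inner integral is
$O(XP^{-1/4})$, as required.

If $b$ is the characteristic function of a disc, let $d(s)$ be the distance from
$\gamma(s)$ to the boundary circle. Then $f=0$ for $|x|<d(s)$, so the inner
integral is $O(X\min(1,P^{-1/2}/d(s)))$. Along a geodesic in $\mathbb H$, the
hyperbolic cosine of the distance to a fixed point has second derivative at least
$1$. Hence, in any unit interval of $s$, the set where $d(s)<y$ has measure
$O(y^{1/2})$ for $y\le1$. A dyadic decomposition gives
\[
\int_\gamma\min\bigl(1,P^{-1/2}/d(s)\bigr)\,ds\ll\ell_\gamma P^{-1/4},
\]
which proves the claim.
\end{proof}

\subsection{The distribution of the traces modulo one}

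We return to the family $\cM_\tau$. Orbits on different members of the family are
identified by their free homotopy classes, and we write $t_\gamma(\tau)$ for the
trace. An orbit is called \emph{crossing} if it meets $\beta$ transversally. In
this subsection $\tau$ lies in a fixed compact interval $J_0$, on which the
implied constants may depend.

\begin{lemma}\label{twist}
To every crossing orbit one can assign an integer $N\ge1$ and a real number
$\sigma$, both independent of $\tau$, such that for all $\tau\in J_0$
\begin{gather}
N\ll\log t_\gamma(\tau),\qquad
|t_\gamma'(\tau)|\le\tfrac12N\,t_\gamma(\tau),\qquad
t_\gamma''(\tau)\gg e^{-|\sigma|}\,t_\gamma(\tau),\label{derivs}\\
\#\{\gamma\text{ crossing}:\ t_\gamma(\tau)\le Y,\ e^{|\sigma|}>Z\}
\ll\frac{Y^2\log Y}{Z}\qquad(Y\ge2,\ Z\ge1).\label{winding}
\end{gather}
\end{lemma}

\begin{proof}
Let $N$ be the number of crossings, counted with multiplicity, and mark one of
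them. The axis of $\gamma$ meets successive lifts $B_i$ of components of $\beta$,
with $B_1$ the marked one and $\gamma B_i=B_{i+N}$. Orient each $B_i$ towards the
left of the axis.

Let $d_i$ be the distance from $B_i$ to $B_{i+1}$. It is at least some $d_*>0$
that depends only on $\cM$ and $\beta$. Let $\sigma_i$ be the signed distance
along $B_i$, at $\tau=0$, from the foot of the common perpendicular with
$B_{i-1}$ to the foot of the common perpendicular with $B_{i+1}$. Put
$\sigma=\sigma_1$. The perpendiculars lie in the lifted pieces. So the twist
leaves $d_i$ unchanged and replaces $\sigma_i$ by $\sigma_i+\tau$.

Carry a frame alternately along the $B_i$ and along the perpendiculars. Since
$B_i$ separates $B_{i-1}$ from $B_{i+1}$, every perpendicular step goes to the
same side of the frame. This gives
\[
t_\gamma(\tau)=\operatorname{tr}\prod_{i=1}^N
\begin{pmatrix}e^{(\sigma_i+\tau)/2}&0\\0&e^{-(\sigma_i+\tau)/2}\end{pmatrix}
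\begin{pmatrix}\cosh\frac{d_i}2&\sinh\frac{d_i}2\\[2pt]
\sinh\frac{d_i}2&\cosh\frac{d_i}2\end{pmatrix}.
\]
Expanding the trace, we obtain a sum of positive terms,
\begin{equation}\label{signs}
t_\gamma(\tau)=\sum_{\epsilon\in\{\pm1\}^N}q(\epsilon),\qquad
q(\epsilon)=\prod_{i=1}^Ne^{\epsilon_i(\sigma_i+\tau)/2}\,c_i(\epsilon).
\end{equation}
Here $\epsilon_{N+1}=\epsilon_1$, and $c_i(\epsilon)$ is $\cosh\frac{d_i}2$ if
$\epsilon_i=\epsilon_{i+1}$ and $\sinh\frac{d_i}2$ otherwise.

The two constant sign vectors give $t_\gamma\ge2(\cosh\frac{d_*}2)^N$, which is
the first bound in (\ref{derivs}). Differentiation multiplies $q(\epsilon)$ by
$\frac12\sum\epsilon_i$, which gives the second.

For the third bound, pair each $\epsilon$ with the vector $\epsilon'$ in which
$\epsilon_1$ is reversed. At most two of the factors $c_i$ change. So the product
of the $c_i$ changes by a factor between $\theta$ and $1/\theta$, where
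$\theta=\tanh^2\frac{d_*}2$. It follows that
\[
\min\bigl(q(\epsilon),q(\epsilon')\bigr)
\ge\tfrac12\theta\,e^{-|\sigma+\tau|}\bigl(q(\epsilon)+q(\epsilon')\bigr).
\]
At least one of the two vectors has $|\sum\epsilon_i|\ge1$. Summing over the
pairs gives $t_\gamma''\ge\frac18\theta e^{-|\sigma+\tau|}t_\gamma$.

The same pairing shows that
\begin{equation}\label{Apm}
t_\gamma(\tau)=A_+e^{(\sigma+\tau)/2}+A_-e^{-(\sigma+\tau)/2},\qquad
\theta\le A_+/A_-\le1/\theta ,
\end{equation}
where $A_\pm$ are built from the $d_i$ and from $\sigma_i+\tau$ with $2\le i\le N$.

To prove (\ref{winding}), fix the component of $\beta$ that carries the marked
crossing, and fix its lift $B_1$. Let $\zeta$ generate the stabilizer of $B_1$,
with translation length $\ell_\zeta$. An orbit with a marked crossing on this
component is an element $\gamma\in\Gamma$ whose axis crosses $B_1$, taken up to
conjugation by powers of $\zeta$.

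Such a $\gamma$ maps one of the half-planes bounded by $B_1$ strictly into
itself. So does $\gamma\zeta^n$, whose axis therefore also crosses $B_1$. Passing
from $\gamma$ to $\gamma\zeta^n$ leaves $B_1,\dots,B_{N+1}$ unchanged and
replaces $B_0$ by $\zeta^{-n}B_0$. Hence it shifts $\sigma$ by $\pm n\ell_\zeta$
and leaves $A_\pm$ unchanged.

Choose $n$ so that the new value of $\sigma$ lies in $[0,\ell_\zeta)$. Then
$|\sigma|=|n|\ell_\zeta+O(1)$, and (\ref{Apm}) gives
\[
t_{\gamma\zeta^n}(\tau)\ll e^{-|n|\ell_\zeta/2}\,t_\gamma(\tau).
\]
The marked orbit $\gamma\zeta^n$ and the integer $n$ determine $\gamma$. By
(\ref{count}) and the bound on $N$, a given $n$ therefore accounts for
$O(Y^2e^{-|n|\ell_\zeta}\log Y)$ orbits with $t_\gamma(\tau)\le Y$. Summing over
the $n$ with $e^{|n|\ell_\zeta}\gg Z$, and over the components of $\beta$, gives
(\ref{winding}).
\end{proof}

Nearly integral traces are detected by the Fej\'er kernel
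\begin{equation}
F(t):=\Bigl(\frac{\sin\pi Kt}{K\sin\pi t}\Bigr)^2=\sum_{|m|<K}f_m\,e(mt),
\qquad f_m=\frac1K\Bigl(1-\frac{|m|}K\Bigr).
\end{equation}
It satisfies $0\le F\le1$, equals $1$ at the integers, and has mean $1/K$. Put
\[
Q_X(\tau):=\sum_{\substack{\gamma\ \text{crossing}\\X\le t_\gamma(\tau)\le2X}}
F\bigl(t_\gamma(\tau)\bigr).
\]

\begin{lemma}\label{generic}
For almost every $\tau\in\R$ the surface $\cM_\tau$ is non-arithmetic, and with
$X$ and $K$ as in {\rm(\ref{K})},
\begin{equation}\label{good}
Q_X(\tau)=o\bigl(X^{2\delta}(\log X)^{-2}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The trace of a crossing orbit is a strictly convex function of $\tau$. So it is
transcendental for all but countably many $\tau$, whereas arithmetic groups have
algebraic traces.

Divide $J_0$ into $O(\log X)$ intervals $J$ of length at most $1/\log X$. Suppose
that $X\le t_\gamma(\tau)\le2X$ at some point of $J$. The first two bounds in
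(\ref{derivs}) show that $t_\gamma\asymp X$ on all of $J$. By (\ref{count}), there
are $O(X^2)$ such orbits.

By (\ref{winding}), the orbits with $e^{|\sigma|}>K$ contribute
$O(|J|X^2K^{-1}\log X)$ to $\int_JQ_X$. Each of the others has $t_\gamma''\gg X/K$
on $J$. For these, the second derivative test gives
\[
\int_JF\bigl(t_\gamma(\tau)\bigr)d\tau
\ll\frac{|J|}K+\frac1K\sum_{1\le m<K}\Bigl(\frac K{mX}\Bigr)^{1/2}
\ll\frac{|J|}K+X^{-1/2}.
\]
Adding up over the orbits and the intervals, and using $K\le X^{1/2}$, we find
\[
\int_{J_0}Q_X(\tau)\,d\tau\ll\frac{X^2\log X}K+X^{3/2}\log X
\ll\frac{X^{2\delta}}{(\log X)^4}.
\]
Hence the series $\sum_{X=2^r}Q_X(\tau)X^{-2\delta}(\log X)^2$ is integrable over
$J_0$. Its terms tend to zero almost everywhere on $J_0$, and $J_0$ was arbitrary.
\end{proof}

\subsection{The correction to $\sA$}

\begin{proof}[Proof of the Proposition]
Define
\[
H_X:=\sum_{0<|m|<K}f_m\,h_m .
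\]
This is the Fourier transform of $G(2\cosh\frac u2)$, where
$G=\sum_{0<|m|<K}f_mG_m$. Since $G(t)=0$ for $t\ge2X$, the support lies in
$|u|\le2\log2X$. Lemma \ref{transform} gives
\[
H_X(p)\ll\frac1K\sum_{1\le m<K}(X/m)^{1/2}\ll(X/K)^{1/2},
\]
and also
\[
G(t)=t\,W(t/X)\Bigl(F(t)-\frac1K\Bigr)+O\Bigl(\frac{\log K}K\Bigr).
\]
On the support of $W(t/X)$ one has $|du|\asymp dt/X$, and $\int_0^1F^2\le1/K$.
Plancherel's theorem now gives the second bound in (\ref{Hnorms}).

Fix $\tau$ as in Lemma \ref{generic}. Let $a$ be admissible on $\cM_\tau$, and put
$b=a-\sA$, so that $(b\Psi_n,\Psi_n)=\tilde a_n$. Multiply (\ref{traceformula})
by $f_m$ and sum over $0<|m|<K$. On the orbit side we restore the term $m=0$,
which is $O(X^2K^{-1}\log X)$ by (\ref{count}). The result is
\begin{equation}\label{sum}
\sum_nH_X(p_n)\tilde a_n=\sum_\gamma W(t_\gamma/X)F(t_\gamma)\int_\gamma b
+O\Bigl(\frac{X^2\log X}K+\frac{X^2\log X}{(KX)^{1/4}}\Bigr).
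\end{equation}
The first error term is $o(X^{2\delta})$ by (\ref{K}). So is the second, because
$2-\frac14(3-2\delta)<2\delta$ is equivalent to $\delta>\frac56$.

On the left of (\ref{sum}), the numbers $\tilde a_n$ are bounded. By Lemma
\ref{transform} and Weyl's law, the imaginary $p_n$ contribute $O(X^{1/2})$, and
the $p_n\ge8KX$ contribute $O(1)$.

On the right we have $\int_\gamma b\ll\log X$, and the orbits fall into four
groups.
\begin{itemize}
\item The crossing orbits contribute $O(Q_X(\tau)\log X)=o(X^{2\delta})$, by
(\ref{good}).
\item The non-primitive orbits and the multiples of components of $\beta$
contribute $O(X\log^2X)$. Indeed, a non-primitive orbit with $t_\gamma\le2X$
repeats a primitive one of trace $O(X^{1/2})$.
\item The primitive orbits in the pieces other than $\Sigma$ contribute
$o(X^{2\delta})$. This follows from (B) and from (\ref{equi}) applied to those
pieces with the function $1$.
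\item The primitive orbits in $\Sigma$ have $F(t_\gamma)=1$, by (A).
\end{itemize}
For the last group, partial summation in (\ref{equi}) gives
\[
\sum_{\gamma\subset\Sigma\ \text{primitive}}W(t_\gamma/X)\int_\gamma b
=\bigl(c\,\nu(b)+o(1)\bigr)X^{2\delta},\qquad
c=2\int_1^2W(y)\,y^{2\delta-1}dy>0 .
\]
Since $\nu(b)=\nu(a)-\sA$, this is (\ref{bias}).
\end{proof}

\section{Summary and discussion}

We have proved lower bounds for the rate of quantum ergodicity on non-arithmetic
hyperbolic surfaces. They improve the exponent $\frac12$ of (\ref{old}) in every
genus, and they come within $4/g^2$ of the exponent $\frac14$ observed in
\cite{AT}. They concern the same statistic $S_1(E;A)$ and the same kind of
observable as those computations. They hold at every large energy and in every
eigenbasis. If Sarnak's conjecture is true, its exponent is therefore the best
possible one for the class of non-arithmetic surfaces, and this remains so on
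submanifolds of Teichm\"uller space of the kind given by the Corollary.

The proof also shows that a model of independent fluctuations cannot describe
all non-arithmetic surfaces. Suppose that the $\tilde a_n$ were independent
Gaussian variables with variance $O(E_n^{-1/2})$ and mean $O(E_n^{-1/2})$. The sum
over a unit window would then have bounded mean and variance, and L\'evy's
maximal inequality would give $Y_j=O(\sqrt{\log j})$ almost surely. In contrast,
(\ref{Ybounds}) implies
\[
\max_{j\le\sqrt E}Y_j\ge E^{(1-\rho_2)/2-\varepsilon}.
\]
The exponent is positive and tends to $\frac14$ as $\delta\to1$. The cause is
visible in (\ref{bias}): the matrix elements have a common oscillating drift,
whose amplitude is set by the invariant measure $\nu$ of the arithmetic piece.

The result has limits. It gives no upper bound, so it does not prove Sarnak's
conjecture, and on each fixed surface its exponent remains larger than $\frac14$.
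It holds for almost every twist without naming an individual one. The surfaces
satisfy condition (A) and thus form a null set in moduli space, and the three
systems computed in \cite{AT} are not covered. A power improvement of (\ref{old})
for a typical hyperbolic surface remains open.

\end{document}
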